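\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{question}[prop]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathit{id}}
\newcommand{\Diff}{\mathit{Diff}^1_\mu(M)}
\newcommand{\SL}{\mathit{SL}}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\diam}{diam}
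\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A dichotomy between domination and periodicity for conservative $C^1$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a $C^1$ version of the periodic approximation theorems of Halmos, Lax and Alpern.
A conservative $C^1$ diffeomorphism of a closed connected manifold either has a dominated splitting, or is a $C^1$ limit of smooth conservative diffeomorphisms that permute cyclically a family of small boxes filling almost all the manifold.
In the second case it is also a limit of diffeomorphisms for which almost every point is periodic.
This answers a question of Avila, Crovisier and Wilkinson.

It follows that the generic conservative diffeomorphism without a dominated splitting is rigid and of rank one.
In particular, the generic area-preserving $C^1$ diffeomorphism is either Anosov or not mixing.
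\end{abstract}

\section{Introduction and statement of the results}

\emph{In what follows $M$ is a closed, connected, oriented Riemannian manifold of dimension $d\ge2$, with volume $\mu(M)=1$. Conservative means preserving the volume form, and smooth means $C^\infty$.}

Let $\Diff$ be the space of conservative $C^1$ diffeomorphisms, with the $C^1$ topology.
A \emph{dominated splitting} for $f\in\Diff$ is a continuous invariant splitting $TM=E\oplus E'$ into nonzero subbundles such that, for some $n$, we have $\|Df^nv\|>\|Df^nv'\|$ for all unit vectors $v\in E$, $v'\in E'$ based at the same point.
Its existence is an open condition. When $d=2$ it means that $f$ is Anosov.

The problem considered here is to decide \emph{which conservative maps can be approximated by maps that are periodic on most of the space.}
The state of the problem depends on the category.

\begin{description}
\item[{\it Measurable situation:}]
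Cyclic permutations of intervals are weakly dense among automorphisms, by Halmos~\cite{H}.
Many generic properties follow from this, see Katok and Stepin~\cite{KS}.

\item[{\it Continuous situation:}]
By Lax~\cite{L} and Alpern, every volume-preserving homeomorphism is uniformly close to a cyclic permutation of small cubes.
See \cite{AP}, where the theorem of Oxtoby and Ulam~\cite{OU} is derived from this fact.

\item[{\it Differentiable situation:}]
Domination is an obstruction.
Without it, one can create a periodic ball, and even a dense set of them, by the work of Bonatti, D\'iaz and Pujals~\cite{BDP}, Bonatti and Crovisier~\cite{BC} and Avila~\cite{Av}.
Those results give no control on the measure of the balls.
\end{description}

The first two results are the starting point of Bochi and Fayad~\cite{BF}, who fix an $\SL(2,\R)$ cocycle, vary the underlying automorphism or homeomorphism, and obtain dichotomies between uniform hyperbolicity and zero exponents.
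For diffeomorphisms, the known dichotomies concern the derivative cocycle.
After Ma\~n\'e, Bochi~\cite{B} and Bochi and Viana~\cite{BV}, it was proved by Avila, Crovisier and Wilkinson~\cite{ACW} that the generic $f\in\Diff$ either has a dominated splitting, and is then ergodic and nonuniformly hyperbolic, or has only zero exponents almost everywhere.
This says little about the dynamics in the second case.
They ask \cite[question~2]{ACW} whether every map of zero metric entropy is a $C^1$ limit of almost everywhere periodic diffeomorphisms.

\subsection{The approximation theorem}

\begin{defn}
A \emph{periodic box} of $g\in\Diff$ is a set $W\subset M$, identified with a closed cube of $\R^d$ by a smooth conservative chart, such that for some $p\geq1$ the sets $W,g(W),\dots,g^{p-1}(W)$ are disjoint and $g^p=\id$ on $W$.
The union of these sets is the \emph{orbit} of $W$.
\end{defn}

We show that domination is the only obstruction.

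\begin{theorem}\label{t.main}
For every $f\in\Diff$ the following are equivalent:
\begin{itemize}
\item[(i)] $f$ has no dominated splitting;
\item[(ii)] for every $\eta>0$, $f$ is a $C^1$ limit of smooth conservative diffeomorphisms having a periodic box whose iterates have diameter less than $\eta$ and whose orbit has measure greater than $1-\eta$;
\item[(iii)] $f$ is a $C^1$ limit of maps $g\in\Diff$ for which $\mu$-almost every point is periodic.
\end{itemize}
\end{theorem}

No genericity is assumed.
Since a dominated splitting forces positive metric entropy \cite[corollary~1]{ACW}, the question above has a positive answer:

\begin{corol}
Every $f\in\Diff$ of zero metric entropy is a $C^1$ limit of almost everywhere periodic conservative diffeomorphisms.
If $d=2$, so is every $f$ that is not Anosov.
\end{corol}

\subsection{The generic case}

As in the other two categories, periodic approximation describes the generic map.
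Recall that $f$ is \emph{rigid} if $f^{p_m}\to\id$ in measure for some $p_m\to\infty$, and of \emph{rank one} if there is a sequence of Rokhlin towers such that every measurable set is approximated by unions of their levels.

\begin{corol}\label{c.generic}
For the generic $f\in\Diff$:
\begin{itemize}
\item either $f$ has a dominated splitting;
\item or $f$ is rigid and of rank one. In particular it has simple singular spectrum and is not mixing.
\end{itemize}
In the second case, for every Lipschitz $V\colon M\to\R$ and almost every $x$, the Schr\"odinger operator on $\ell^2(\Z)$ with potential $V(f^nx)$ has no eigenvalue.
\end{corol}

For instance, mixing is a meager property on every surface other than the torus.

\medskip

Here is the idea of the proof of theorem~\ref{t.main}.
As in \cite{BF}, we set aside a small region where we have control, and send all the other orbits through it.
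Our region is a periodic box.
We drill a thin channel in it and perturb so that almost every outside orbit crosses a small \emph{gate} in the channel.
We also make the exponents much smaller than the measure of the box.
An excursion of duration $\tau$ from the gate to itself is then nearly affine on cubes of size $e^{-\delta\tau}$, with $\delta$ small on average.
The main geometric fact is that any piecewise affine rearrangement of cubes of size $e^{-k}$ can be performed, up to a small set, in $O(k)$ steps that are $C^1$-close to the identity.
So each excursion can be \emph{undone} inside the box in time $O(\delta\tau)$.
By Kac's formula this takes up a volume $O(\delta)$, which is available.
The linear bound is essential: $O(k\log k)$ steps would be too many.

\subsection{Structure of the paper}

Section~\ref{s.cube} proves the linear bound.
It combines the Peano snake of Alberti, Crippa and Mazzucato~\cite{ACM} with the permutation network of Bene\v{s}~\cite{Be}.
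Section~\ref{s.closing} uses it to close an abstract return map.
Theorem~\ref{t.main} is proved in section~\ref{s.proof}, and corollary~\ref{c.generic} in section~\ref{s.conseq}.
The appendix contains two standard extension lemmas and the random perturbation that brings the orbits to the gate.

\section{Rearranging a cube}\label{s.cube}

A \emph{rearrangement} of $\Omega\subset\R^d$ is the time-one map $\Phi$ of a smooth time-dependent divergence-free field $V_t$ with compact support in the interior of $\Omega$.
Its \emph{length} is the infimum of $\int_0^1\|DV_t\|_\infty\,dt$ over such fields.
Length is subadditive, and invariant under inversion and under conjugation by similarities.
For rearrangements of disjoint sets performed simultaneously, it is at most the maximum of the lengths.
If $\Phi$ has length $\ell$, then $\|D\Phi^{\pm1}\|\le e^\ell$, and $\Phi$ is a product of $n$ rearrangements of length at most $2\ell/n$.

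Let $I=[-\frac12,\frac12]^d$.
For a cube $Q$, we write $tQ$ for the concentric cube that is $t$ times as large, and $|Q|$ for its volume.
In this section $k$ is a large integer, and constants depend only on $d$ and on the constants in the hypotheses.

\subsection{Changing the metric}

Let $\Delta=\mathrm{diag}(5,\frac15,1,\dots,1)$.

\begin{lemma}\label{l.snake}
For $0\le j\le k$, let $\phi_j$ be a rearrangement of $\Delta^j(I)$ of length $\ell_j$.
Then
$$
(\Delta^{-k}\phi_k\Delta^k)\circ\dots\circ(\Delta^{-1}\phi_1\Delta)\circ\phi_0
$$
is a rearrangement of $CI$ of length at most $C(k+\sum\ell_j)$.
\end{lemma}

\begin{proof}
Assume first $d=2$.
Following \cite{ACM}, we fold a long rectangle inside a square without cutting it.
A \emph{tile} is a smooth conservative embedding of $R=[0,1]\times[-w,w]$ in a unit square with these properties.
It meets the boundary exactly along the ends $\{0,1\}\times[-w,w]$, which are centered on two different sides; it is an isometry near the ends; and the two complementary regions have equal areas.
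For a small $w$, fix a straight tile (a translation), a tile turning right and a tile turning left.

Divide the square into $5\times5$ cells.
Start at the middle cell of the west side, make the steps
\texttt{SSENNNWNEE}, and then either \texttt{SSSSEENWNNNESS} or \texttt{EESWWSEESSWNWS}.
These paths visit every cell once, and end at the middle of the east and of the south side, respectively.
Using them and their symmetric images, refine each tile to a chain of $25$ tiles scaled by $\frac15$, with the same entrance and exit points.
The two regions complementary to this chain again have equal areas, because every cell is visited.
Starting from the straight tile $\iota_0$ and iterating, we get conservative embeddings $\iota_j$ of $\Delta^j(R)$ in the unit square, with $\|(D\iota_j)^{\pm1}\|\le C$ and $\|D^2\iota_j\|\le C5^j$.

There are rearrangements $\Psi_j$ of a fixed square, of bounded length, with $\Psi_j\circ\iota_j=\iota_{j+1}\circ\Delta$.
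Indeed, rescale the cells of generation $j$ to unit size.
Around each entrance or exit point, take coordinates $(x,y)$ with $x$ in the direction of travel.
Apply there the flow of the Hamiltonian $xy\log5$, cut off outside a disc of radius $\frac1{10}$.
This preserves the cells and equals $\Delta$ near the ends of the tiles.
In each cell we now have two conservative embeddings of $R$ that agree near the ends and have the same complementary areas.
By the theorems of Smale~\cite{Sm} and Moser~\cite{Mo}, a rearrangement of the cell carries one to the other.
Only finitely many configurations occur, so the length is bounded.

After a similarity, $I\subset R$.
Let $\Theta_j=\Psi_{j-1}\cdots\Psi_0$, which equals $\iota_j\Delta^j$ on $R$ (we identify $R$ with $\iota_0(R)$).
Then
$$
\Delta^{-j}\phi_j\Delta^j=\Theta_j^{-1}(\iota_j\phi_j\iota_j^{-1})\Theta_j .
$$
A field $V$ supported in $\Delta^j(R)$ satisfies $\|V\|_\infty\le5^{-j}\|DV\|_\infty$.
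Hence $\iota_j\phi_j\iota_j^{-1}$ has length at most $C\ell_j$.
In the product the $\Theta_j$ telescope, and the bound follows.

If $d>2$, take products with the identity, and multiply the field generating $\Psi_j$ by a cutoff function of the other $d-2$ variables.
\end{proof}

\begin{lemma}\label{l.comb}
Let $e^{-Ck}\le h\le1$ and $2\le D\le4$.
There is a rearrangement of $C'I$, of length $O(k)$, that translates every $x\in I$ with $\dist(x_1,h\Z)\ge h/k$ by $\pm De_2$, the sign being given by the parity of $\lfloor x_1/h\rfloor$.
\end{lemma}

\begin{proof}
Take a function $u(x_1)$, supported in a bounded interval, with $u'=\pm D$ where required, and $|u|\le Ch$, $|u'|\le C$, $|u''|\le Ck/h$.
Use the flow, in the planes $(x_1,x_2)$, of the Hamiltonian $u(x_1)\chi(x_2,\dots,x_d)$, where $\chi$ is a fixed cutoff function.
If $25^{-j}\asymp h$, its conjugate by $\Delta^j$ has length $O(k)$.
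Apply lemma~\ref{l.snake}.
\end{proof}

\subsection{Permutations}

\begin{lemma}\label{l.sort}
Take a grid of mesh $h\ge e^{-Ck}$, and call \emph{core} of a grid cube the set of its points at distance at least $h/k$ from its boundary.
For every permutation of the grid cubes contained in $I$, there is a rearrangement of $C'I$, of length $O(k)$, that performs it on the cores by translations.
\end{lemma}

\begin{proof}
Apply lemma~\ref{l.comb} to each pair of coordinates $(x_i,x_{i+1})$, $i\in\Z/d\Z$, with $D\in2h\Z$.
This separates the cubes into $2^d$ distant groups according to the parities of their coordinates.
Translating each group, we make all parities equal.
These operations will be undone at the end.
So we are reduced to the following problem: a cube is divided into $5^n$ cells per side, with $n=O(k)$, and we must permute the \emph{atoms} $\frac12c$ of its cells $c$.

Every permutation of a finite product $X_1\times\dots\times X_n$ is a composition of permutations that modify only the coordinate $1,2,\dots,n,\dots,2,1$, successively \cite{Be}.
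(For $n=2$ this is the decomposition of a regular bipartite multigraph into perfect matchings, and the general case follows by induction.)
Applying this to the $d$ coordinates, we may assume that only the second coordinate of the cells is modified.
We then apply it to the $n$ digits of that coordinate in base $5$, starting with the least significant.

Tile each $\Delta^j(I)$, $j\le n$, with cubic cells of the original size.
Group the cells of $\Delta^{j-1}(I)$ into blocks of five along $e_2$.
The map $\Delta$ sends such a block onto a block of five cells of $\Delta^j(I)$ along $e_1$.
By lemma~\ref{l.soft}, a rearrangement of the new block carries the five flattened atoms onto its own atoms, in any prescribed order, by affine maps with linear part $\Delta^{-1}$.
Doing so in all blocks defines a rearrangement $\phi_j$ of bounded length.
The map $\Xi=\phi_n\Delta\cdots\phi_1\Delta$ is a translation on every atom.
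The orders prescribed in $\phi_j$ amount to an arbitrary permutation of the $j$-th digit, depending on all other digits and coordinates.
Thus the required permutation is performed by $(\Xi')^{-1}\Xi$, for two suitable choices $\Xi$, $\Xi'$.
By lemma~\ref{l.snake}, $\Delta^{-n}\Xi$ and $\Delta^{-n}\Xi'$ have length $O(n)$.
\end{proof}

\subsection{Piecewise affine maps}

A point $x$ is \emph{$k$-regular} for a map $T$ if $T$ is defined and affine on $B(x,e^{-k})$, with linear part $A\in\SL(d,\R)$ satisfying $\|A^{\pm1}\|\le e^k$.

\begin{lemma}\label{l.affine}
Let $G\subset I$ be open and $T\colon G\to I$ be injective.
There is a rearrangement $\Phi$ of $CI$, of length at most $Ck$, such that $\Phi=T$ on $B(x,e^{-Ck})$ for all $k$-regular points $x$ outside a set of volume $C/k$.
\end{lemma}

\begin{proof}
\emph{First case:} we only consider regular points with $A=\id$.
Take a grid of mesh $h=e^{-k}/d$.
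On each cube containing such a point, $T$ is a translation by $w'+w''$, where $w''\in(h/k^2)\Z^d$ and $|w'|=O(h/k^2)$.
A rearrangement of the cube, of bounded length, translates its core by $w'$: cut off a linear potential in a layer of thickness $h/k$.
Since $T$ is injective, the translations by $w''$ define a partial permutation of the grid of mesh $h/k^2$, and lemma~\ref{l.sort} applies.
We lose only the points near the walls of the two grids.

\emph{Linear parts:} let $A\in\SL(d,\R)$ with $\|A^{\pm1}\|\le e^k$.
We claim that some rearrangement of $CI$ of length $O(k)$ is $O(k)$-regular, with linear part $A$, at all points of $I$ outside a set of volume $O(1/k)$.
This is clear for bounded matrices.
It passes to products of boundedly many matrices, since exceptional volumes add.
By the singular value decomposition, it suffices to treat $A=\Delta^{2j}$ with $1\le j=O(k)$.
Apply lemma~\ref{l.comb} with $h=25^{-j}$.
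In the plane $(x_1,x_2)$, the map $\Delta^j$ turns the displaced columns into squares whose doubles have disjoint interiors.
Turn each square by the rotation $R$ of angle $\pi/2$; this has bounded length.
In the original coordinates the linear part is $\Delta^{-j}R\Delta^j=R\Delta^{2j}$, and the length is $O(k)$ by lemma~\ref{l.snake}.
Composing with $R^{-1}$ proves the claim.

\emph{General case:} by lemma~\ref{l.sort}, spread the cores of the $h$-cubes that contain regular points in a larger cube, so that their $C$-fold dilates are disjoint.
Apply the claim to each of them, with the linear part of $T$ on that cube.
We obtain $\Phi_1$ such that $T\Phi_1^{-1}$ is a translation on $B(\Phi_1(x),e^{-O(k)})$, for all regular $x$ outside a set of volume $O(1/k)$.
Apply the first case to $T\Phi_1^{-1}$.
\end{proof}

\section{Closing a return map}\label{s.closing}

The return times to the gate will be integrable, but nothing more.
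So we cannot treat the whole gate with the precision needed for the longest excursions.
In this section we build a device in which each point stays for a time proportional to its own complexity.

\subsection{Statement}

We use two large powers of $3$, denoted $b$ and $\Lambda$, that depend only on $d$.
Put $k_j=b^j$.
Let $\Sigma\subset\R^d$ be an open set that contains:
\begin{itemize}
\item the interior of a \emph{reservoir} $\cR$, a translate of $[0,1]\times[0,3^N]^{d-1}$;
\item a compact convex body $F^\circ$ disjoint from $\cR$, identified with a subset of $(27\Lambda)^{-1}I$ by a conservative affine map;
\item a bounded connected open set $\Omega_0$ that contains $F^\circ$ and the interior of a corner unit cube of $\cR$, and meets the interior of no other unit cube of $\cR$.
\end{itemize}
Constants may depend on $F^\circ$ and $\Omega_0$, but not on $N$.

Let $G\subset F^\circ$ be open and $T\colon G\to F^\circ$ be injective.
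Let $E=E_{j_0}\sqcup\dots\sqcup E_J\subset G$ be measurable, and write $E_{>j}=\bigcup_{i>j}E_i$.
Let $(m_j)_{j\ge j_0}$ be nonincreasing, with $m_{j_0}\ge1$ and $m_j\ge k_j^{-2}$.
Assume that, in the coordinates given by the identification above:
\begin{itemize}
\item[(a)] the points of $E_j$ are $k_j$-regular for $T$;
\item[(b)] $\dist(E_j,E_{>j})\ge e^{-k_j}$ and $\dist(TE_j,TE_{>j})\ge e^{-k_j}$;
\item[(c)] the $e^{-k_j}$-neighborhoods of $E_{>j}$ and of $TE_{>j}$ have volume at most $m_{j+1}$.
\end{itemize}
Finally, let $\nu=\tau\,dx$, where $\tau\ge0$ is locally constant on $G$ and $\tau\le Dk_j$ on $E_j$.
Extend $T$ by the identity on $\cR$.

\begin{prop}\label{p.closing}
Assume that $j_0$ is large, $H\ge1$, and
\begin{equation}\label{e.room}
C\sum_{j=j_0}^{J+1}m_j\Big(1+\frac{k_j}{H}\Big)\le|\cR| .
\end{equation}
Then there is a rearrangement $S$ of $\Sigma$, given by an isotopy of length at most $H+C$ that moves points by at most $C$, such that $T\circ S$ has a periodic box with the following property.
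The map $S$ sends each iterate of the box into $G$ or into $\cR$, and the images that lie in $G$ cover $E$ up to $\nu$-measure
$C\nu(E)/k_{j_0}+CD\sum_{j\le J}m_j$.
\end{prop}

\subsection{Chains of registers}

A \emph{chain} is a finite list of \emph{registers} $(B_i,L_i,P_i,\phi_i^-,\phi_i^+)$, $i\ge1$.
Here $B_1=\frac19I$, and $B_{i+1}$ is $B_i$ or $\frac13B_i$.
The maps $\phi_i^\pm$ are rearrangements of $B_i$ of length at most $H$.
The \emph{link} $L_i\subset B_{i+1}$ and the \emph{parking} $P_i\subset B_i$ are disjoint closed cubes, possibly empty, and the last link is empty.
Up to scaling, the triples $(B_i,L_i,P_i)$ belong to a fixed finite list.
Put $L_0=F^\circ$.

Points travel by the following rules.
A point of $F^\circ$ starts by descending at register $1$.
A point descending at register $i$ is moved by $\phi_i^-$.
If it lands in $L_i$, it next descends at register $i+1$; if it lands in $P_i$, it next ascends at register $i$.
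A point ascending at register $i$ is moved by $\phi_i^+$.
If it lands in $L_{i-1}$, it next ascends at register $i-1$, or returns to $F^\circ$ when $i=1$.

\begin{lemma}\label{l.chain}
If $\sum|9B_i|\le|\cR|$, these rules are performed by a rearrangement $S$ of $\Sigma$, whose isotopy has length at most $H+C$ and moves points by at most $C$.
\end{lemma}

\begin{proof}
A Peano curve starting at the given corner orders the triadic cubes of $\cR$ of each side $3^{-n}\le1$.
These orders are compatible with inclusion, and consecutive cubes share a face.
Along the curve, place consecutive triadic cubes $R_i$ congruent to $9B_i$; this is possible because their sides do not increase.
In the interior of $R_i$ put, in standard position, two disjoint translates $B_i^-$, $B_i^+$ of $B_i$.
They hold the descending and the ascending points.
Put $B_0^+=F^\circ$.

The map $S$ first applies $\phi_i^\pm$ in $B_i^\pm$.
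It then exchanges $B_i^-$ and $B_i^+$ inside $R_i$, for $i\ge1$.
Finally, for even $i$ and then for odd $i$, it exchanges the copies of $L_i$ in $B_i^+$ and in $B_{i+1}^-$.
This exchange fixes $B_i^-$, $B_{i+1}^+$ and the copy of $P_i$ in $B_i^+$, and takes place in $R_i\cup R_{i+1}$, or in $\Omega_0$ if $i=0$.
The exchanges exist by lemma~\ref{l.soft}.
Their length is bounded because there are finitely many configurations up to similarity.
\end{proof}

\subsection{Proof of proposition~\ref{p.closing}}

\paragraph{Grids.}
Take nested grids of meshes $h_j=3^{-k_j}$, $j\ge j_0$, with a common origin, and speak of \emph{$j$-cubes}.
The core of a $j$-cube is obtained by removing a layer of thickness $h_j/k_j$; it is a union of $(j+1)$-cubes.
Call $x\in E$ \emph{good} if, for all $j$, both $x$ and $Tx$ are at distance at least $2h_j/k_j$ from the walls of the $j$-cubes.
Averaging over the origin, we can arrange that the other points have measure at most $C\nu(E)/k_{j_0}$.
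For a good $x\in E_j$, let $U_x=B(x,e^{-3k_j})$.
Each of $U_x$ and $T(U_x)$ lies in the core of an $i$-cube for every $i\le j$.

Let $\cC_j^+$ be the family of $j$-cubes containing a good point of $E_{>j-1}$, and $\cC_j^-$ the family of those containing the image of such a point.
By (c), each family has total volume at most $m_j$.
By (b), each splits into \emph{current} cubes, which come from $E_j$, and \emph{pending} cubes, which come from $E_{>j}$.

\paragraph{The chain.}
Let $s_j$ be the least power of $3$ that is at least $\min\{(9\Lambda)^{-1},3m_j^{1/d}\}$, and let $Q_j=s_jI$.
Fix a translate $Y'$ of $I$ and a cube $Y$ disjoint from $I$ that contains $2CY'$, where $C$ comes from lemma~\ref{l.affine}.
Choose $\Lambda$ so that lemma~\ref{l.sort}, applied to a cube containing $I\cup Y$, gives rearrangements of $\Lambda I$.
Let $Y_j$, $Y_j'$ be the images of $Y$, $Y'$ under $x\mapsto s_jx$.

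We shall define rearrangements $\Phi_j^\pm$ of $\Lambda Q_j$, of length $O(k_j)$.
\emph{Stage $j$} of the chain consists of $O(1+k_j/H)$ registers with $B=\Lambda Q_j$.
Together they apply $\Phi_j^-$ to descending points and $(\Phi_j^+)^{-1}$ to ascending points.
The last one has link $Q_j$ and parking $Y_j$; the others have link $B$ and no parking.
After the stage come registers with identity maps, link $\Lambda^{-1}B$ and no parking, which reduce $B$ to $\Lambda Q_{j+1}$.
The chain ends with a register with identity maps and parking $B$.
By \eqref{e.room}, lemma~\ref{l.chain} applies.

Suppose that a point leaves stage $j$ upwards at position $z\in Q_j$, follows the rules, with $T$ applied at each return to $F^\circ$, and comes back down to stage $j$.
Denote by $T_j(z)$ its position on arrival.
This partially defined map depends only on the earlier stages, and $T_{j_0}=T$.
Write $\Pi_j^\pm=\Phi^\pm_{j-1}\cdots\Phi^\pm_{j_0}$.
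We maintain two properties:
\begin{enumerate}
\item $\Pi_j^\pm$ translates the cores of the cubes of $\cC_j^\pm$ onto cores of $j$-cubes in $\frac12Q_j$. Moreover $T_j\Pi_j^+=\Pi_j^-T$ on $U_x$ for every good $x\in E_{>j-1}$.
\item There may be a \emph{marker} $Z_j$. This is the core of a $j$-cube in $Q_j\setminus\frac12Q_j$ on which $T_j=\id$.
\end{enumerate}
Both hold for $j=j_0$, without a marker.

\paragraph{Inductive step.}
By lemma~\ref{l.sort}, choose $\Psi_j^\pm$ permuting the cores of $j$-cubes as follows.
The pending cubes of $\cC_j^\pm$ go from their present positions into $\frac12Q_{j+1}$, where there is room by (c).
The current cubes go into $Y_j'$.
The marker goes to a position in $Y_j\setminus CY_j'$, the same for both signs.

The map $\hat T=\Psi_j^-\Pi_j^-T(\Psi_j^+\Pi_j^+)^{-1}$ is injective on the union of the translated balls $U_x$, for good $x\in E_j$.
It sends this subset of $Y_j'$ into $Y_j'$, and it is $3k_j$-regular at the centers.
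Lemma~\ref{l.affine} gives a rearrangement $\Gamma_j$ of $CY_j'$ that equals $\hat T$ on the ball of radius $e^{-C'k_j}$ around each center, except for a set of centers of volume $Cs_j^d/k_j$.
The $\nu$-measure lost is at most $CDm_j$.
Since $C'$ depends only on $d$, we can choose $b$ so that each of these balls contains the $(j+1)$-cube of its center.

Let $\cZ_j$ consist of these $(j+1)$-cubes, together with those that make up the displaced marker.
They lie in $Y_j$, and $\Gamma_j^{-1}\Psi_j^-T_j(\Psi_j^+)^{-1}=\id$ on them.
Use lemma~\ref{l.sort} twice more, now for $(j+1)$-cubes.
Let $\pi_j$ permute $\cZ_j$ cyclically, and let $\omega_j$ exchange one cube of $\cZ_j$ with a cube in $Q_{j+1}\setminus\frac12Q_{j+1}$, whose core we call $Z_{j+1}$.
Both maps fix all other cores.
(If $\cZ_j$ is empty, both are the identity and there is no marker.)
Define
$$
\Phi_j^+=\omega_j\Psi_j^+,\qquad \Phi_j^-=\omega_j\pi_j\Gamma_j^{-1}\Psi_j^- .
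$$
The cores of the cubes of $\cC_{j+1}^\pm$ are affected only by $\Psi_j^\pm$, so property~1 persists.
The map $\Phi_j^-T_j(\Phi_j^+)^{-1}$ permutes a family of cores cyclically, by translations.
One of them is $Z_{j+1}$, and the others are in the parking.
Hence $T_{j+1}=\id$ on $Z_{j+1}$.

\paragraph{Conclusion.}
The last register turns $Z_{J+1}$ back, so this cube is periodic.
Passing from a cube to its core at stage $i$ loses a proportion at most $2d/k_{i+1}$.
So the orbit of $Z_{J+1}$ fills a proportion at least $1-C/k_{j_0}$ of every cube of every $\cZ_j$.
Since $\tau$ is constant on each $U_x$, the three losses add up to the stated bound.
(If no marker was ever created, that bound is already at least $\nu(E)$; discard the chain, take $S=\id$ and any box in $\cR$.)
\qed

\section{Proof of theorem~\ref{t.main}}\label{s.proof}

The theorem will follow from the next statement.

\begin{prop}\label{p.main}
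Let $g_0\in\Diff$ be smooth, with periodic boxes $W_1,\dots,W_n$, $n\ge1$, whose orbits are disjoint and have total measure $1-\sigma$.
Let $W_i'\subset W_i$ be smaller concentric cubes, $\cU$ an open neighborhood of $g_0$, and $\eta>0$.
Then some smooth $g\in\cU$ equals $g_0$ on the orbits of the $W_i'$ and has a further periodic box with the following properties.
Its orbit is disjoint from those of the $W_i'$ and has measure at least $\sigma/n-\eta$, and its iterates have diameter less than $\eta$.
\end{prop}

\subsection{Gates}\label{ss.gates}

We make the same construction in each box $W$, of period $p$.
Take a smooth log-concave function $\chi\colon W\to[0,1]$, compactly supported in the interior and equal to $1$ near $W'$.
Translate the coordinates $(x,y)\in\R\times\R^{d-1}$ so that, for some $a>0$, the cube $[-a,a]^d$ lies in $\{\chi=1\}$, and both this cube and the axis $\{y=0\}$ miss $W'$.
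Let $\Theta$ be smooth, nondecreasing and log-concave, with $\Theta(s)=s^{d-1}/(d-1)$ for $0\le s\le10$ and $\Theta$ constant for $s\ge11$.
For small $r$, and in cylindrical coordinates with $s=|y|$, put
$$
\psi=r^d\,\Theta(s/r)\,\chi,\qquad V_r=s^{2-d}\big((\partial_s\psi)\,\partial_x-(\partial_x\psi)\,\partial_s\big).
$$
The field $V_r$ is smooth and divergence-free, and $\psi$ is a first integral.
We have $|V_r|=O(r)$ and $|DV_r|=O(1)$, with $|DV_r|=O(r)$ where $s\ge11r$.
On $\{\chi=1\}$ it has the form $r\,u(s/r)\,e_1$, where $u=1$ on $[0,10]$ and $u=0$ on $[11,\infty)$.

Let $K=\{\psi\ge r^d\Theta(1)\}$.
The part of $[-a,a]^d$ outside $K$ is the \emph{channel} $\{|x|\le a,\ s<r\}$.
In every half-plane bounded by the axis, $\psi$ is log-concave, so the level $r^d\Theta(1)$ is a regular closed curve.
This curve contains the segment $\{|x|\le a,\ s=r\}$.
Thus $\partial K$ is made of closed orbits of $V_r$, all of which run along the channel.

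Given a small $\eps>0$, let $f_1$ be $g_0$ precomposed, in each box, with the time-$\eps$ map of $V_r$.
Put $v=\eps r$.
A \emph{gate} is a set
$$
F=[x_0,x_0+v)\times\{|y|<r\},\qquad x_0\in[0,v).
$$
Let $\hat K$ be the union of the $g_0$-orbits of the $n$ sets $K$; it is $f_1$-invariant.
Let $K^*$ be the union of $\hat K$ and of the $g_0$-orbits of the cubes $[-a,a]^d$.
We use the compositions of \emph{moves} of levels $\ge k_0$ defined in \S~\ref{ss.moves}.

\begin{lemma}\label{l.gate}
If $k_0$ is large, there is a composition of moves $h$ such that $g=f_1\circ h$ equals $f_1$ on $K^*$, and almost every point outside $\hat K$ has a $g$-iterate in one of the $n$ gates.
\end{lemma}

\begin{proof}
By proposition~\ref{p.random}, choose moves so that $f_1\circ\tilde h$ is ergodic.
Obtain $h$ by deleting every move whose ball $D_i$ meets $K^*$.
Then $g=f_1\circ\tilde h$ outside an $O(2^{-k_0})$-neighborhood $U$ of $K^*$, so almost every $g$-orbit enters $U$.

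Every point of the compact set $\partial\hat K\cup\overline{K^*\setminus\hat K}$ has an $f_1$-iterate, positive or negative, in one of the open sets $\{|x|<a/2,\ s<2r\}$.
By compactness, if $k_0$ is large, the same holds for $g$ and all points of $U\setminus\hat K$.
Since $\hat K$ is $g$-invariant, that iterate is in a channel.
There $g^p$ is the translation by $ve_1$, so the orbit meets the gate.
\end{proof}

Note that $g=g_0$ near the orbits of the $W_i'$.
Also, $g$ is $O(\eps)$-close to $g_0$ in the $C^1$ topology, provided $r$ is small and $k_0$ is large.

\subsection{Lowering the exponents}

For a linear map $A$, let $\varrho(A)$ be the Euclidean norm of the vector of logarithms of its singular values.
This function is subadditive, and $\log\|A\|\le\varrho(A)$.
The quantity
$$
\cL(g)=\inf_N\frac1N\int\varrho(Dg^N)\,d\mu
$$
is upper semicontinuous on $\Diff$.
It is the integral of the invariant function $\lambda=\lim\frac1N\varrho(Dg^{\pm N})$.
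We lower it by exchanging expanded and contracted directions, as in \cite{B,BV,BF}.

\begin{lemma}\label{l.exponents}
Among the smooth maps in $\cU$ that equal $g_0$ near the orbits of the $W_i'$, the infimum of $\cL$ is zero.
\end{lemma}

\begin{proof}
If $A_1,A_2\in\SL(d,\R)$, there is a rotation $R$ with
\begin{equation}\label{e.rotate}
\varrho(A_2RA_1)^2\le\varrho(A_1)^2+\varrho(A_2)^2 .
\end{equation}
Indeed, match the singular directions by a signed permutation.
The cross term has mean zero over all permutations.

Let $g_1$ be in our class and $\gamma>0$.
It has periodic boxes slightly larger than the $W_i'$.
Apply \S~\ref{ss.gates} to them with a very small $\eps$.
We get $g$ with $\cL(g)\le\cL(g_1)+\gamma$ and $\int_{\hat K}\lambda\le\gamma$.
Fix $N$ with $\|\frac1N\varrho(Dg^N)-\lambda\|_1<\gamma$.
Almost every periodic point has $\lambda=0$, since $Dg^q=\id$ at density points of the set of fixed points of $g^q$.
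By lemma~\ref{l.gate}, there is therefore a set $F^*$ of nonperiodic points in the gates, on which the two limits defining $\lambda$ are uniform, such that finitely many iterates of $F^*$ carry all but $2\gamma$ of $\int\lambda$.

For a large $m$, take $B\subset F^*$ such that the sets $g^t(B)$, $|t|\le m$, are disjoint, and $B$ is maximal mod~$0$.
Then $F^*\subset\bigcup_{|t|\le2m}g^t(B)$ mod~$0$, and so $5m\int_B\lambda\ge\cL(g)-2\gamma$.
Pass to a compact subset of $B$ and use Vitali's lemma.
With an arbitrarily small error in measure, this replaces $B$ by a finite union of disjoint tiny balls, centered in $B$, whose iterates $|t|\le m$ are disjoint.

Each ball is translated along the channel many times, if $r$ is small.
During this time we turn it gradually, by a $C^1$-small perturbation supported in its iterates.
We do so in such a way that the concentric ball of half the volume undergoes the rotation given by \eqref{e.rotate} for the derivatives over the times $[-m,0]$ and $[0,m]$.
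For the new map $g'$, a crossing of the tower contributes at most $\sqrt2\,m\lambda+o(m)$ to $\varrho$ on the inner half of a ball, and $2m\lambda+o(m)$ on the rest.
Between crossings, bound $\varrho$ by the Birkhoff sum of $\frac1N\varrho(Dg^N)$, plus $O(N)$.
Integrating, we get for large $m$
$$
\cL(g')\le\cL(g)-\frac{2-\sqrt2}2\,m\int_B\lambda+2\gamma\le0.95\,\cL(g_1)+4\gamma .
$$
Deleting the moves of very high level makes $g'$ smooth, and by semicontinuity it increases $\cL$ by less than $\gamma$.
Since $g_1$ and $\gamma$ are arbitrary, the infimum is zero.
\end{proof}

\subsection{Proof of proposition~\ref{p.main}}

\paragraph{Step 1: the constants.}
Fix $\chi$ and $a$ as in \S~\ref{ss.gates}.
Fix $\eps$ so small that the perturbations below, which have $C^1$ size $O(\eps)$, stay in $\cU$.
Next fix $\kappa\ll\eta$, and then a very small $\delta>0$.
Apply lemma~\ref{l.exponents} to cubes containing the supports of the functions $\chi$.
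This lets us assume that $\frac1N\int\log\|Dg_0^N\|<\delta$ for some $N$.
Then take $r$ small and $k_0$ large, and let $g$ be given by lemma~\ref{l.gate}.
Constants denoted $C$ may depend on $\chi,a,\eps,\kappa$, but not on $\delta$ or $r$.

Call \emph{admissible} any map obtained from $g$ by deleting moves.
As $r\to0$, admissible maps are uniformly Lipschitz and converge uniformly to $g_0$.
The convergence is $C^1$ away from the orbits of the axes, which form a compact $g_0$-invariant set of measure zero.
So there is a continuous function $\varphi\ge\delta$, independent of $r$, such that $\int\varphi<3\delta$ and
$$
\log\|Dg'^N(z')\|\le N\varphi(z)\qquad\text{if $g'$ is admissible and }\dist(z,z')\le r .
$$

\paragraph{Step 2: the complexity of an excursion.}
By lemma~\ref{l.gate}, the iterates of one of the gates $F$ cover a set of measure at least $\sigma/n$.
Let $T$ be the first return map to $F$, let $\tau$ be the return time, and put $\nu=\tau\,d\mu|_F$.
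By Kac's formula, $\sigma/n\le\nu(F)\le1$.

Consider a point of the tower over $F$, outside a set of measure $o(1)$.
The values of $x$ mod $v$ at its previous and next passages through $F$ do not depend on $x_0$.
Averaging over $x_0$, we can thus assume that, outside a set of $\nu$-measure $9\kappa$, both $z$ and $Tz$ are at distance at least $2\kappa v$ from the two ends of $F$.
Let $F^\circ$ be the set of points of $\bar F$ at distance at least $\kappa v$ from the ends.

For $z\in F$ define
$$
k(z)=\sum_{0\le t<\tau(z)}\varphi(g^tz)+\log\frac1{\dist(z,\partial F)}+\log\frac1{\dist(Tz,\partial F)} .
$$
For small $r$ we have
\begin{equation}\label{e.k}
k\ge\delta\tau+2\log\frac1r,\qquad \int_Fk\,d\mu\le3\delta+Cr^d\log\frac1r\le4\delta .
\end{equation}
Take an orbit segment of an admissible map that stays within distance $r$ of a part of the excursion of $z$.
Cut it into blocks of length $N$ in the $N$ possible ways, and average.
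We find that the derivative along the segment has norm at most $e^{k(z)}$.
Its inverse has norm at most $e^{dk(z)}$, since volume is preserved.

It follows that, up to time $\tau(z)$, the iterates of $B_z=B(z,e^{-3k(z)})$ stay within distance $e^{-2k(z)}$ of those of $z$.
The last one lies in $F$.
No intermediate one meets $F$.
Otherwise the corresponding iterate of $z$, being outside $\hat K$, would be in the channel within $e^{-2k(z)}$ of an end of $F$, and then $z$ or $Tz$ would be equally close to the other end.
Therefore
\begin{equation}\label{e.slow}
\tau\text{ is constant and }\tfrac12k(z)\le k\le2k(z)\text{ on }B_z,\qquad T(B_z)\supset B(Tz,e^{-(d+3)k(z)}) .
\end{equation}

Consider the maximal dyadic cubes $Q$ containing a point $z_Q$ with $\diam Q<e^{-3k(z_Q)}$.
They partition $F$ mod~$0$.
Put $k_Q=k(z_Q)$, so that $\diam Q\ge\frac12e^{-3k_Q}$.
Keep finitely many of them, with $Q\cup T(Q)\subset F^\circ$, covering $F$ up to $\nu$-measure $10\kappa$.

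\paragraph{Step 3: making the return map piecewise affine.}
Let $L_Q=\lceil2(d+10)k_Q\rceil$.
Delete all moves of level at least $L_Q$ whose ball $D_i$ meets one of the sets $g^t((1-\kappa)Q)$, $0\le t<\tau(z_Q)$.
Such a set is at distance at least $e^{-(d+4)k_Q}$ from the complement of $g^t(Q)$.
So these balls lie in the interior of $g^t(Q)$, and the other cubes are not affected.
Delete also all moves of level at least $\max L_Q$.
The resulting map $g'$ is smooth, and on $g^t((1-\kappa)Q)$ it is the truncation of $g$ at level $L_Q$.

By (M1) in \S~\ref{ss.moves}, the orbits under $g$ and $g'$ of a point of $(1-2\kappa)Q$ stay within distance $C\tau e^{k_Q}2^{-L_Q}\le e^{-(d+7)k_Q}$ until time $\tau$.
So $T'=g'^\tau$ maps $(1-2\kappa)Q$ into $T(Q)$.
By the chain rule its second derivative is at most $e^{A_1k_Q}$, where $A_1$ depends only on $d$.

Divide $(1-2\kappa)Q$ into cubes $c$ of side comparable to $e^{-(A_1+d+1)k_Q}$.
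On each of them, $T'$ is a conservative affine map precomposed with a map that, after rescaling $c$ to unit size, is $O(e^{-k_Q})$-close to the identity in $C^2$.
By lemma~\ref{l.paste} there is a smooth conservative $\vartheta$, supported in the cubes $c$ and $\eps$-close to the identity in $C^1$, such that $T''=T'\circ\vartheta$ is affine on each $(1-\kappa)c$.
Let $G$ be the union of the interiors of the cubes $(1-\kappa)c$, and $E$ the union of the cubes $(1-2\kappa)c$.
Since $\kappa\ll\eta$, we have $\nu(E)\ge\sigma/n-\eta/2$.

\paragraph{Step 4: the reservoir.}
Inside $(-a,a)^d\cap\{y_1\ge0\}$, take a smooth convex closed curve in the plane $(x,y_1)$ that is flat near the origin.
Its inner collar, multiplied by a small cube, has conservative coordinates $(t,\tilde y)$, with $t\in\R/\ell\Z$ and $0\le\tilde y_1\le y_1$, that coincide with $(x,y)$ near the origin.
This choice depends only on $a$.
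Add to $V_r$ the divergence-free field
$$
r\,\big(1-u(|\tilde y|/r)\big)\,\zeta_1(\tilde y_1/r)\,\zeta_2(\tilde y)\,\partial_t .
$$
Here $\zeta_1=0$ on $(-\infty,2]$ and $\zeta_1=1$ on $[3,\infty)$, and $\zeta_2$ is a fixed cutoff function, equal to $1$ for $|\tilde y|\le a'$, where $a'$ is small.
This field is bounded in $C^1$ and supported in the interior of $K$.
Hence it changes $g'$ by $O(\eps)$, and only in $K$.
Choose $r$ so that $\ell/v$ is an integer.

For $|x|\le a'$ and $y$ in the set
$$
\mathcal Y=\{|y|<10r\}\cup\{y_1>3r,\ |y|<a'\},
$$
the total field is $re_1$.
So the slab $\Sigma=(x_0,x_0+v)\times\mathcal Y$ is translated by $ve_1$ at each of its next $\lfloor a'/2v\rfloor$ returns to $W$.
The points of $\Sigma$ with $y_1\ge11r$ go around the collar, and their first return to $\Sigma$ is the identity.

Use on $\Sigma$ the rescaled coordinates $((x-x_0)/v,\ y/(A_2r))$, where $A_2\ge11$ is a large constant depending on $d$.
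Then $F^\circ$ is a fixed thin cylinder, which a conservative affine map sends into $(27\Lambda)^{-1}I$.
The region $y_1\ge11r$ contains a reservoir $\cR$, with its corner at a fixed position and $|\cR|\ge r^{1-d}/C$.
We are in the setting of section~\ref{s.closing}, with $F^\circ$ and $\Omega_0$ independent of $r$.

Let $H=1/(Cr)$, with $C$ large.
A rearrangement $S$ of $\Sigma$ of rescaled length at most $2H$ is a product of $\lfloor a'/2v\rfloor$ rearrangements that are $\eps$-close to the identity in the original coordinates.
Insert these in the successive translates of $\Sigma$, and compose the last one with $\vartheta$.
We obtain a smooth map in $\cU$, equal to $g_0$ on the orbits of the $W_i'$.
Its first return to $\Sigma$ is $T''\circ S$ on $S^{-1}(G)$, and $S$ on $S^{-1}(\cR)$.

\paragraph{Step 5: closing.}
We check the hypotheses of proposition~\ref{p.closing} for $T''$, in the rescaled coordinates.
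Let $j_0$ be the first index with $k_{j_0}\ge\log\frac1r$.
Put $E\cap Q$ in $E_j$, where $j$ is the first index with $k_j\ge A_3k_Q$.
If $A_3$ is large, depending on $d$, then (a) and (b) hold, thanks to the margins left in the cubes $c$.
By \eqref{e.k}, $\tau\le k_j/\delta$ on $E_j$.

On the cubes $Q$ that make up $E_{>j}$ we have $k>k_j/(2A_3)$.
By \eqref{e.slow}, if $k(z)<k_j/(4A_3)$ then $z$ is at distance at least $e^{-k_j}$ from those cubes, and $Tz$ is at distance at least $e^{-k_j}$ from their images.
The parts of the neighborhoods in (c) that lie outside $F$ have volume $O(e^{-k_j})$.
So (c) holds with
$$
m_{j+1}=\big|\{z\in F;\ k(z)\ge k_j/(4A_3)\}\big|+k_{j+1}^{-2},\qquad m_{j_0}=C .
$$
Rescaling multiplies volumes by a factor comparable to $r^{-d}$.
Since the $k_j$ grow geometrically, \eqref{e.k} gives $\sum m_jk_j\le C\delta r^{-d}$.
Together with $m_j\le C$, this implies $\sum m_j\le C\log\frac1r$.
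The left side of \eqref{e.room} is therefore at most $C\delta r^{1-d}+C\log\frac1r$.
This is less than $|\cR|$, by the choice of $\delta$ and $r$.

Proposition~\ref{p.closing} now provides $S$, and hence a periodic box for the map of step~4.
In the original units, its orbit has measure at least
$$
\nu(E)-\frac{C}{\log(1/r)}-\frac C\delta\,r^d\log\frac1r\ \ge\ \frac\sigma n-\eta .
$$
The orbit consists of excursions outside $\hat K$ and of passages through the orbit of $[-a,a]^d$, so it misses the orbits of the $W_i'$.
The iterates of the box have diameter $O(r)$ along the excursions, in the translates of $\Sigma$, and around the collar.
\qed

\subsection{End of the proof}

\emph{(ii) or (iii) implies (i).}
If the fixed points of $g^q$ have positive measure, then $Dg^q=\id$ at their density points, so $g$ has no dominated splitting.
Since domination is open, neither has $f$.

\emph{(i) implies (ii).}
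By \cite[theorem~6]{BDP}, for every $\eps>0$ one of the following holds.
Either a conservative $\eps$-perturbation of $f$ has a periodic point whose derivative at the period is the identity, or all homoclinic classes of all nearby conservative maps have dominated splittings, with uniform constants.
By \cite{BC}, $M$ is a homoclinic class for the generic conservative map.
Uniform domination passes to the limit, so (i) excludes the second alternative.

Smooth maps are dense in $\Diff$ by \cite{Av}.
After smoothing, a small local perturbation restores the periodic point and its derivative.
Lemma~\ref{l.paste}, applied in a tiny cube around that point, then gives a smooth $g_1$ close to $f$ with a periodic box, whose orbit is as small as we like.
Proposition~\ref{p.main} with $n=1$ yields (ii).

\emph{(i) implies (iii).}
Starting from $g_1$, apply proposition~\ref{p.main} repeatedly.
Let $g_n$ have $n$ periodic boxes, whose orbits have total measure $1-\sigma_n$.
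To obtain $g_{n+1}$, take $\eta=2^{-n}$, and shrink the boxes so that their orbits lose measure at most $2^{-n}$.
Then $\sigma_{n+1}\le(1-\frac1n)\sigma_n+2^{1-n}$, so $\sigma_n\to0$.
Choose the neighborhoods so that $g_n$ converges in $\Diff$ to a map $g$ close to $f$.
This map equals $g_n$ on an invariant set of periodic points of measure at least $1-\sigma_n-2^{1-n}$.
Hence almost every point is periodic for $g$.
\qed

\section{Consequences. Questions}\label{s.conseq}

\subsection{Proof of corollary~\ref{c.generic}}

Let $\cU_m$ be the set of $f$ for which there are $p\geq1$ and a compact set $B$ with the following properties.
The sets $f^t(B)$, $0\le t<p$, are disjoint and have diameter less than $1/m$; their union has measure greater than $1-1/m$; and $\dist(f^px,x)<e^{-p^2}$ on that union.
The set $\cU_m$ is open.
By theorem~\ref{t.main}, its union with the open set of maps having a dominated splitting is dense.
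So the generic map without domination lies in every $\cU_m$.

For such a map the heights $p$ tend to infinity, which gives rigidity.
The diameters of the levels tend to zero, which gives rank one.
Almost every $x$ lies in infinitely many of the towers.
For the corresponding $p$ we have $|V(f^{t+p}x)-V(f^tx)|\le C^pe^{-p^2}$ for $|t|\le p$.
By Gordon's lemma~\cite{G}, a bounded potential with such superexponentially accurate repetitions admits no eigenvalue.
\qed

\subsection{Some open questions}

Theorem~\ref{t.main} supplies, for diffeomorphisms, the first step of the method of \cite{BF}.
We have not carried out the remaining steps.

\begin{question}
Let $r\ge1$ and let $A\colon M\to\SL(2,\R)$ be $C^r$-generic.
Over the generic $f\in\Diff$ without dominated splitting, is the cocycle $A$ either uniformly hyperbolic or of zero exponent?
\end{question}

\begin{question}
Does theorem~\ref{t.main} hold for symplectic diffeomorphisms in dimension at least $4$?
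\end{question}

\appendix
\section{Appendices}

\subsection{Two extension lemmas}

Both statements are standard consequences of Moser's method~\cite{Mo}.

\begin{lemma}\label{l.soft}
Let $\Omega\subset\R^d$ be open and connected.
Let $C_i\subset\Omega$ be finitely many disjoint compact convex bodies, and $A_i$ conservative affine maps such that the $A_i(C_i)$ are disjoint subsets of $\Omega$.
Then some rearrangement of $\Omega$ equals $A_i$ on each $C_i$.
\end{lemma}

\begin{proof}
By the disc theorem, there is a compactly supported isotopy whose final map equals $A_i$ near $C_i$.
Correct the Jacobian of the final map in the connected set $\Omega\setminus\bigcup C_i$.
Then correct the isotopy, keeping its ends fixed.
\end{proof}

\begin{lemma}\label{l.paste}
Let $\kappa,\eps>0$.
If a smooth conservative map $\Psi\colon I\to\R^d$ is sufficiently $C^2$-close to the identity, then there is a smooth conservative diffeomorphism, supported in the interior of $I$ and $\eps$-close to the identity in $C^1$, that equals $\Psi^{-1}$ on $(1-\kappa)I$.
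\end{lemma}

\begin{proof}
Cut off $\Psi^{-1}-\id$.
The Jacobian of the resulting map is $C^1$-close to $1$, and equals $1$ outside a fixed compact subset of the connected open shell between $(1-\kappa)I$ and $\partial I$.
Moser's correction in that shell is $C^1$-small.
\end{proof}

\subsection{Random moves}\label{ss.moves}

The notation in the rest of the appendix is independent of the previous sections.
Put $r_k=2^{-k}$ and $\delta_k=k^{-2}$.
For each large $k$, choose a maximal $r_k$-separated subset of $M$.
An index $i$ of \emph{level} $k$ stands for one of its points $c_i$.
Let $B_i=B(c_i,2r_k)$ and $D_i=B(c_i,6r_k)$.
Using a fixed finite conservative atlas, choose divergence-free fields $V_{i,\xi}$, linear in $\xi\in\R^d$, supported in $B(c_i,5r_k)$, equal to $\delta_kr_k\xi$ on $B(c_i,4r_k)$, and with $C^j$ norms $O(\delta_kr_k^{1-j}|\xi|)$.

A \emph{move} $\gamma_i$ is the composition of the time-one maps of $V_{i,\xi}$ and $V_{i,\xi'}$, where $|\xi|,|\xi'|\le1$.
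To \emph{delete} it is to set $\xi=\xi'=0$.
Split each level into a bounded number of \emph{layers} in which the $D_i$ are disjoint.
Let $h_k$ be the composition of the moves of level $k$, layer by layer, and let
$$
h=h_{k_0}\circ h_{k_0+1}\circ h_{k_0+2}\circ\cdots .
$$
The following properties hold for large $k_0$, uniformly in the parameters.
\begin{itemize}
\item[(M1)] The map $h$ is in $\Diff$ and is $O(1/k_0)$-close to the identity. Its truncation $h_{k_0}\circ\dots\circ h_{L-1}$ at level $L$ has $C^2$ norm $O(\delta_L2^L)$, is $O(\delta_L2^{-L})$-close to $h$ in $C^0$, and tends to $h$ in $C^1$.
\item[(M2)] The point $h(x)$ depends on $\gamma_i$ only if $x\in D_i$.
\end{itemize}
Indeed, (M1) follows from the chain rule, since consecutive truncations differ by $O(\delta_L)$ in $C^1$.
Property (M2) holds because the levels $\ge k$ act first and move points by less than $r_k/10$.

\begin{prop}\label{p.random}
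Let $f\in\Diff$, and let all parameters $\xi,\xi'$ be independent and uniform in the unit ball.
Then $g=f\circ h$ is almost surely ergodic.
\end{prop}

From now on, constants may depend on $f$ and $k_0$.
Let $g^{(i)}$ be $g$ with $\gamma_i$ deleted.
The maps composed before and after $\gamma_i$ are conservative and uniformly bi-Lipschitz, so:
\begin{itemize}
\item[(M3)] Let $i$ have level $k$ and $x\in B_i$. Given the other moves, the law of $g(x)$ has density at most $C(\delta_kr_k)^{-d}$, and is carried by the set $g(D_i)$, which does not depend on $\gamma_i$. Its density is at least $c(\delta_kr_k)^{-d}$ on $B(g^{(i)}(x),c\delta_kr_k)$.
\end{itemize}

We first show that orbits rarely come back very close to themselves.
The fine moves then act like independent noise, and it remains to show that the noisy system equidistributes fast.

\subsection{Close returns}

The idea of perturbing at an isolated point of a nearly closed orbit appears in Kaloshin and Hunt~\cite{KH}.

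\begin{lemma}\label{l.return}
Let $q(n,r)=\E\,\mu\{x;\ \dist(g^nx,x)\le r\}$.
If $L\ge k_0$ and $r\ge r_L$, then $q(n,r)\le(nL)^{C\log2n}r^d$.
\end{lemma}

\begin{proof}
Let $Z(n)$ be the supremum of $q(j,r)/r^d$ over $1\le j\le n$ and $r\ge r_L$.
By (M3), $Z(1)\le C$.
Let $n\ge2$ and $m=\lfloor n/2\rfloor$.
For an orbit $x_0,\dots,x_n$, let $x_b$ be the point nearest to $x_m$ among those with $0\le b<n$, $b\ne m$, and let $R$ be their distance.
Note that $|b-m|\le m$.
The orbits with $R\le24r$ contribute at most $CnZ(m)r^d$.

Otherwise, let $k\ge k_0$ be the first level with $12r_k<R$.
Then $k\le L$ and $R\le Cr_k$.
Some $i$ of level $k$ has $x_m\in B_i$, and no other $x_t$, $t<n$, is in $D_i$.
Fix $k$, $b$, $i$, and put $x=x_m$, $y=x_{m+1}$.
The pair $(x,y)$ satisfies these conditions:
\begin{itemize}
\item $g^{-t}x\notin D_i$ for $1\le t\le m$, and $g^ty\notin D_i$ for $0\le t\le n-m-2$;
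\item $\dist(g^{-m}x,g^{n-m-1}y)\le r$;
\item $\dist(g^{b-m}z,z)\le Cr_k$, where $z=x$ if $b<m$, and $z=y$ if $b>m$.
\end{itemize}
By (M2), the set of all pairs satisfying them does not depend on $\gamma_i$.
By (M3), the contribution is at most $C(\delta_kr_k)^{-d}$ times the expected measure of the set of such pairs in $B_i\times g(D_i)$.
Integrate first in the variable other than $z$; the second condition gives a factor $Cr^d$.
Then integrate in $z$ and sum over $i$; since the $D_i$ have bounded overlap, the third condition gives a factor $CZ(m)r_k^d$.
Summing over $k$ and $b$, we get $Z(n)\le CnL^{2d+1}Z(\lfloor n/2\rfloor)$, and the lemma follows.
\end{proof}

Fix a large $L$ and put $\sigma=12r_L$.
Keep the moves of levels $<L$, and draw those of levels $\ge L$ afresh at each iteration.
This defines a Markov chain $(X_t)$ with stationary measure $\mu$.
Denote its transition operator by $P$, and its stationary law and expectation by $\bP$ and $\bE$; they depend on the moves that were kept.
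By (M2), these moves and the trajectory have the same joint law as for $g$, until the trajectory first comes within distance $\sigma$ of one of its earlier points.
In particular, for $r\ge\sigma$,
\begin{equation}\label{e.return}
\P\big(\text{two of }X_0,\dots,X_n\text{ are within distance }r\big)\le(nL)^{C\log2n}r^d .
\end{equation}
We write $\sK$ for any quantity of the form $\exp(O(\log^2L))$.

\subsection{Spreading of the noise}

\begin{lemma}\label{l.hs}
There is $n=L^{O(1)}$ such that the Hilbert--Schmidt norm satisfies $\E\|P^{n+1}\|_{HS}^2\le\sK$.
\end{lemma}

\begin{proof}
The transition densities are at most $\sK\sigma^{-d}$, and those of two points at distance greater than $\sigma$ have disjoint supports.
Let $X$, $Y$ be two trajectories of the chain with $X_0=Y_0$ and independent fresh moves.
It suffices to prove that $\P(\dist(X_n,Y_n)\le\sigma)\le\sK\sigma^d$.

Let $\rho(X)$ be the least distance between two of $X_0,\dots,X_n$.
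By symmetry, assume $\rho(X)\le\rho(Y)$.
Fix a small constant $\theta$, and then a large $C_1$.
The case $\rho(X)\le C_1\sigma$ is covered by \eqref{e.return}.
Otherwise $R<\rho(X)\le2R$ for one of $O(L)$ dyadic numbers $R$, which we fix.

\emph{First case:} $\dist(X_t,Y_t)>\theta R$ for some $t<n$.
At the first such time the distance is at most $R/2$, by the Lipschitz bound.
So $Y_t$ is at distance greater than $\theta R$ from all other points of both trajectories.
Hence $Y_t\in B_i$ for some $i$ of a level $k<L$ with $r_k\asymp R$, and $D_i$ contains none of those other points.
Condition on everything but $\gamma_i$.
On this event, $X$ and $Y_0,\dots,Y_t$ do not depend on $\gamma_i$, and $Y_n$ is the image of $Y_{t+1}$ under a conservative map that does not depend on $\gamma_i$.
By (M3), the conditional probability of ending within $\sigma$ of $X_n$ is at most $\sK(\sigma/R)^d$.
Sum over $i$ and $t$, and use $\P(\rho(X)\le2R)\le\sK R^d$.
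The total is at most $\sK\sigma^d$.

\emph{Second case:} $\dist(X_t,Y_t)\le\theta R$ for all $t<n$.
Let $k_1\ge k_0$ be the first level with $12r_{k_1}\le R/2$.
No move of level $\ge k_1$ is used at two different times.
So we may bound the probability in the model where the levels $k_1,\dots,L-1$ are also drawn afresh at each step, the same for both points.
We claim that in this model each step multiplies the $L^2(M\times M)$ norm of a density supported in $\{\dist\le\theta R\}$ by at most $1-L^{-C}$.
The density of $(X_1,Y_1)$ is at most $\sK\sigma^{-d}$.
So the claim bounds the probability of the second case by $\sigma^d$, if $n$ is a large power of $L$.

To prove the claim, note that the levels $>L$ act first.
They do not increase the norm, and they produce a density $w$ supported in $\{\dist\le2\theta R\}$.
Then the layers of levels $L,\dots,k_1$ act by operators $N_1,\dots,N_J$, with $J=O(L)$.
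The remaining maps act isometrically.
Each layer is the composition of two independent copies of a symmetric random map, so $0\le N_j\le1$.
Let $w_j=N_j\cdots N_1w$ and $e=\|w\|^2-\|w_J\|^2$.
Then
$$
\|w_j-w_{j-1}\|^2\le\langle w_{j-1},(1-N_j)w_{j-1}\rangle\le\|w_{j-1}\|^2-\|w_j\|^2 .
$$
By the triangle inequality, $\sum_j\langle w,(1-N_j)w\rangle\le J^2e$.

Fix the first point $x$, use a conservative chart centered at $x$, and let $u=w(x,\cdot)$.
For $y$ near $x$, take the first level $k$ with $12r_k<\dist(x,y)$, or $k=L$ if that level exceeds $L$.
Then $k\ge k_1$, since $\theta$ is small.
A move of level $k$ with $y\in B_i$ either does not affect $x$, or is drawn independently for the two points.
Its layer therefore controls the mean of $|u(y)-u(y')|^2$ over $y'\in B(y,c\delta_kr_k)$.
Put $\alpha(y)=c\delta_L\max(|y|,r_L)$, with $c$ small, and
$$
\mathcal D(u)=\int\alpha(y)^{-d}\int_{B(y,\alpha(y))}|u(y)-u(y')|^2\,dy'\,dy .
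$$
We obtain $\int\mathcal D(w(x,\cdot))\,d\mu(x)\le L^Ce$.

Let $\beta=1+c\delta_L/2$.
Comparing both $u(y)$ and $u(\beta y)$ with the values of $u$ on $B(y,\alpha(y)/2)$, we get $\|u-u(\beta\,\cdot)\|^2\le C\mathcal D(u)$.
But $\|u(\beta\,\cdot)\|=\beta^{-d/2}\|u\|$, so $\delta_L^2\|u\|^2\le C\mathcal D(u)$.
Thus $e\ge L^{-C}\|w\|^2$, as claimed.
\end{proof}

\subsection{Almost invariant sets}

Let $k=\lfloor\log^3L\rfloor$, $s=r_k$ and $\lambda=s^{2d}$.
For $A\subset M$, let $\partial A$ denote the event $1_A(X_0)\ne1_A(X_1)$.
The next argument is modeled on that of Burton and Keane~\cite{BK} in percolation.
A nontrivial set has about $s^{1-d}$ boundary cells at least, while few cells can be the only exit from a set.

\begin{lemma}\label{l.cut}
With probability tending to $1$ as $L\to\infty$, every $A$ with $\bP(\partial A)<\lambda$ satisfies $\min(\mu(A),1-\mu(A))\le s^{1/2}$.
\end{lemma}

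\begin{proof}
For $i$ of level $k$, let $\mathcal A_i$ be the family of sets $A$ with $\bP(\partial A,\ X_0\notin D_i)<\lambda$.
It does not depend on $\gamma_i$.
Put
$$
\beta_i=\sup_{A\in\mathcal A_i}\bP(\partial A,\ X_0\in D_i).
$$
This is measurable, since the supremum can be taken over a countable dense family of sets.

\emph{Upper bound.}
With $n$ from lemma~\ref{l.hs}, let $m=(n+1)L$.
The operator $P^{n+1}$ is within $\frac12$ of one of rank at most $4\|P^{n+1}\|_{HS}^2$.
So $P^m$ is within $2^{-L}$ of one whose rank is at most $L$ times that number.
For any $A$, let $F=1_A(X_{-m})-1_A(X_{m+1})$.
Then
$$
\bE(F\mid X_0,X_1)=(P^*)^m1_A(X_0)-P^m1_A(X_1)
$$
is within $2^{1-L}$, in $L^2(\bP)$, of a space $\mathcal V$ of functions of $(X_0,X_1)$.
This space does not depend on $A$, and $\E\dim\mathcal V\le\sK$.
Let $\Pi$ be the orthogonal projection onto it.

Choose $A\in\mathcal A_i$ attaining at least half of $\beta_i$.
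Let $U_i$ be the event that $X_t\in D_i$ for some $|t|\le m$, and put $F_i=F1_{U_i}$.
Then $\|F-F_i\|^2\le(2m+1)\lambda$.
Let $p_i$ be the $\bP$-probability that $X_0\in D_i$ and $X_t\in D_i$ for some $0<|t|\le m$.
On $\{X_0\in D_i\}$ we have $F=1_A(X_0)-1_A(X_1)$, outside an event of probability $p_i+2m\lambda$.
Conditioning on $(X_0,X_1)$, we deduce that
$$
\beta_i\le C\big(\|\Pi F_i\|^2+4^{-L}+m\lambda+p_i\big).
$$
We have $\bP(U_i)\le Cms^d$, and each trajectory belongs to at most $Cm$ of the $U_i$.
So every unit vector $e$ satisfies
$$
\sum_i\langle F_i,e\rangle^2\le\sum_i\bP(U_i)\,\bE(e^21_{U_i})\le Cm^2s^d .
$$
Hence $\sum\|\Pi F_i\|^2\le Cm^2s^d\dim\mathcal V$.
By \eqref{e.return}, $\E\sum p_i\le\sK s^d$.
There are $O(s^{-d})$ indices, and therefore
\begin{equation}\label{e.upper}
\E\sum_i\beta_i\le\sK s^d .
\end{equation}

\emph{Lower bound.}
Suppose some $A$ violates the conclusion.
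Then it belongs to every $\mathcal A_i$.
Let $t=c\delta_ks$ and
$$
\omega(y)=t^{-d}\min\big(\mu(B(y,t)\cap A),\ \mu(B(y,t)\setminus A)\big).
$$
Mollifying $1_A$ at scale $t/2$ gives a function $u$ with $\|u-1_A\|_1+t\|\nabla u\|_1\le C\int\omega$.
By the Poincar\'e inequality on $M$, $\int\omega\ge cts^{1/2}$.

Now draw $\gamma_i$ again.
By (M3), a point $x\in B_i$ changes side with probability at least $c\,\omega(g^{(i)}x)$.
The set $g^{(i)}(B_i)$ contains the image of $B(c_i,s)$ under $f\circ h_{k_0}\circ\dots\circ h_{k-1}$, and these images cover $M$.
Thus
$$
\sum_i\E(\beta_i\mid\text{all moves but }\gamma_i)\ge c\int\omega\ge c\,\delta_ks^{3/2}.
$$
By \eqref{e.upper} and Markov's inequality, this has probability at most $\sK s^{d-3/2}$, which tends to zero because $d\ge2$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p.random}]
On the event of lemma~\ref{l.cut}, every set $A$ satisfies
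$\min(\mu(A),1-\mu(A))\le s^{1/2}+\bP(\partial A)/\lambda$.
Integrating over level sets, every $u\colon M\to[0,1]$ satisfies
$$
\Big\|u-\int u\Big\|_1\le2s^{1/2}+\frac2\lambda\,\bE|u(X_1)-u(X_0)| .
$$
Let $\psi\colon M\to[0,1]$ be continuous, $N=\lambda^{-3}$, and $u=\frac1N\sum_{t<N}P^t\psi$.
Then $\bE|u(X_1)-u(X_0)|^2=2\langle u,u-Pu\rangle\le2/N$.
It follows that $\E\langle\psi,u\rangle\to(\int\psi)^2$ as $L\to\infty$.

By \eqref{e.return}, the chain and the orbit of $g$ can be coupled up to time $N$, except with probability $\exp(O(\log^6L))\,2^{-dL}$, which tends to zero.
So $\E\frac1N\sum_{t<N}\langle\psi,\psi\circ g^t\rangle$ also tends to $(\int\psi)^2$.
By the mean ergodic theorem, the projection of $\psi$ onto the $g$-invariant functions is almost surely constant.
Letting $\psi$ run over a countable dense set finishes the proof.
\end{proof}

\end{document}
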